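\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ct}{C_{\rm tem}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newtheorem{stat}{Statement}[section]
\newtheorem{theorem}[stat]{Theorem}
\newtheorem{lemma}[stat]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[stat]{Remark}
\numberwithin{equation}{section}

\title{Intermittent steady states, and a phase transition for the stochastic heat equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stochastic heat equation on the line, without drift, when the noise coefficient is comparable to $(1+|u|)^\beta$. With additive noise this equation has no equilibrium. We prove that a faster-growing noise coefficient creates one, and that the threshold is $\beta=3/4$. Below the threshold the solution grows like $t^{1/(4-4\beta)}$. Above it, the solution forgets its initial value and converges to a unique steady state, whose moments are finite exactly below the order $4\beta-3$. For $3/4<\beta<1$ we also find the exact exponents for the size of the exceedance sets of this state, the height of its tallest peak, and the length of its longest island.\\

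\noindent{\it Keywords:} Stochastic heat equation, invariant measure, phase transition, intermittency, islands.\\

\noindent{\it AMS 2020 subject classification:} Primary 60H15; Secondary 35R60, 37L40.
\end{abstract}

\section{Introduction}

Let $\dot W$ be a white noise on $\R\times\R$. The subject of this paper is the long-time behavior of the It\^o--Walsh \cite{Walsh} solution of
\begin{equation}\label{heat}
\frac{\partial}{\partial t}u_t(x)=\frac12\frac{\partial^2}{\partial x^2}u_t(x)+\sigma(u_t(x))\dot W_t(x)\qquad(t>0,\ x\in\R).
\end{equation}
The initial function $u_0$ is nonrandom, bounded and continuous. The function $\sigma$ is Lipschitz continuous, and for some $\beta\in[0,1]$ and $c,C\in(0,\infty)$,
\begin{equation}\label{growth}
c(1+|z|)^\beta\le\sigma(z)\le C(1+|z|)^\beta\qquad(z\in\R).
\end{equation}
We distinguish two cases:
\begin{description}
\item[Case 1.] $3/4<\beta\le1$. When $\beta=1$, the noise coefficient grows as it does in the parabolic Anderson model.
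\item[Case 2.] $0\le\beta<3/4$. This includes additive noise.
\end{description}
Define
\[
\kappa:=\frac1{4(1-\beta)}.
\]
When $\beta=1$, let $\kappa$ be any fixed number in $(1,\infty)$. Thus $\kappa>1$ in Case 1, and $\kappa<1$ in Case 2.

Conus, Joseph and Khoshnevisan \cite{CJK} studied the geometry of $x\mapsto u_t(x)$ at a fixed time, for $\sigma(z)=qz$ and for $\beta=0$. They bounded the measure of the set of tall values in $[0,R]$ between two powers of $R$, and they bounded the length of the longest island by a power of $\log R$. Their stated aim was an exact fractal exponent. Macroscopic dimensions at a fixed time were later found in \cite{KKX}. Intermittency, however, builds up over time, and it is natural to ask what landscape it finally produces.

The two classical examples have no final landscape. If $\sigma$ is constant, then $u_t(x)$ spreads out like $t^{1/4}$. If $\sigma(z)$ is comparable to $z$, then the solution tends to zero locally \cite{KKM}. For the other coefficients in \eqref{growth}, the long-time results known to us concern moments, which grow exponentially when $\beta=1$ \cite{FK} and at most polynomially when $\beta<1$ \cite{CX}. Invariant measures on the whole space have been built with the help of a dissipative drift (see \cite{AT} for a recent treatment), or for weak colored noise in three or more dimensions \cite{TZ,GL,CE}. Those constructions bound a moment of order at least two, uniformly in time. No such bound is possible here, since $\E[u_t(x)^2]\ge c\sqrt t$.

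We show that a final landscape exists in Case 1 all the same. Let $P_t$ be the heat semigroup. Let $\Ct$ be the space of continuous functions $f$ for which the norms $\sup_x\e^{-\lambda|x|}|f(x)|$, $\lambda>0$, are finite. Call a random function $f$ \emph{moderate} if its law is translation invariant and
\begin{equation}\label{moderate}
t^{-\kappa}P_t|f|(0)\to0\quad\text{in probability as }t\to\infty.
\end{equation}
A \emph{steady state} is a continuous $\Ct$-valued process $\{U_t\}_{t\in\R}$, possibly on an enlarged probability space, such that:
\begin{enumerate}
\item $U$ is adapted to a filtration $\{\F_t\}$ in which $\dot W$ is a white noise, and $U$ solves \eqref{heat} on every time interval $[s,\infty)$;
\item the law of $(U,\dot W)$ is invariant under shifts of space and time; and
\item $U_0$ is moderate.
\end{enumerate}

\begin{theorem}\label{th:phase}
In Case 1 there is a steady state $U$ that is a measurable function of the noise, and every steady state is a.s.\ equal to it. Moreover, for every $u_0$ as above and every $K>0$,
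\[
\sup_{|x|\le K}|u_t(x)-U_t(x)|\to0\quad\text{in probability as }t\to\infty.
\]
In particular, $u_t$ converges in law to $U_0$.

In Case 2 there is no steady state. Instead, $t^{-\kappa}u_t(x)$ is bounded in every $L^k(\P)$ as $t\to\infty$, and there is $c>0$ such that, for both signs,
\[
\liminf_{t\to\infty}\P\{\pm u_t(x)>ct^\kappa\}>0.
\]
\end{theorem}

The next two theorems answer, for the steady state, the questions that \cite{CJK} asks at a fixed time. The appropriate gauge is now a power of $R$, so we set
\[
E_\alpha(R):=\{x\in[0,R]:\ U_0(x)\ge R^\alpha\}.
\]

\begin{theorem}\label{th:sojourn}
In Case 1, for $q>0$, we have $\E(|U_0(0)|^q)<\infty$ if and only if $q<4\beta-3$. Suppose in addition that $\beta<1$. Then
\begin{equation}\label{tail}
\P\{\pm U_0(0)>M\}\asymp M^{-(4\beta-3)}\qquad(M\to\infty).
\end{equation}
Furthermore, if $0<\alpha<1/(2\beta-1)$, then
\[
\lim_{R\to\infty}\frac{\log|E_\alpha(R)|}{\log R}=1-(4\beta-3)\alpha\qquad\text{a.s.}
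\]
If $\alpha>1/(2\beta-1)$, then a.s.\ $E_\alpha(R)$ is empty for all large $R$.
\end{theorem}

Following \cite{CJK}, an \emph{$(a,b)$-island} is the closure of a bounded component of $\{x:U_0(x)>a\}$ on which $U_0$ exceeds $b$ somewhere. Let $J(a,b;R)$ be the length of the longest such island in $[0,R]$.

\begin{theorem}\label{th:islands}
If $3/4<\beta<1$, then for all real numbers $a<b$,
\[
\lim_{R\to\infty}\frac{\log J(a,b;R)}{\log R}=\frac{2-2\beta}{2\beta-1}\qquad\text{a.s.}
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Here is a heuristic for the exponents. A peak of height $M$ lives for a time $r=M^{1/\kappa}$ and has width $\sqrt r$. Its mass is a martingale, so such peaks are born at rate $1/(M\sqrt r)$ per unit of space-time. They therefore cover a fraction $r/M=M^{3-4\beta}$ of space. This fraction tends to zero exactly when $\beta>3/4$.
\item The proof of Case 1 of Theorem \ref{th:phase} uses only Lipschitz continuity and the lower bound in \eqref{growth}. It applies to every $\sigma$ that satisfies the intermittency condition $\inf_{z\ne0}|\sigma(z)/z|>0$ of \cite{FK} and has $\sigma(0)\ne0$.
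\item The exponent $3/4$ is known from a small-scale problem. Mytnik and Perkins \cite{MyP} proved pathwise uniqueness when $\sigma$ is H\"older continuous of index above $3/4$. Mueller, Mytnik and Perkins \cite{MMP} proved nonuniqueness for $\sigma(z)=|z|^\beta$ below $3/4$. Their picture of positive and negative clusters that miss one another motivates Lemma \ref{lem:add} below. We use no result from those papers.\qed
\end{enumerate}
\end{remark}

The following is our main technical result. It identifies the rate at which the noise creates positive and negative mass.

\begin{theorem}\label{th:main}
In both cases, $\E|u_t(x)|\asymp t^{\min(1,\kappa)}$ as $t\to\infty$.
\end{theorem}

\noindent\textbf{Open Problem.} We do not settle the critical case $\beta=3/4$. Suppose that $\sigma$ is even and regularly varying. Is it true that a steady state exists if and only if $\int_1^\infty z^2\sigma(z)^{-4}\,\d z<\infty$?\\

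We write $p_t$ for the kernel of $P_t$, $\|\cdot\|_k$ for the $L^k(\P)$-norm, and $f^\pm:=(\pm f)\vee0$. The symbol $\asymp$ means that the ratio of the two sides is bounded away from $0$ and $\infty$. The constants $c,C\in(0,\infty)$ may change from line to line. Since $-u$ solves an equation of the same type as $u$, every estimate for positive parts holds also for negative parts.

Section \ref{sec:main} contains the basic estimates and the proof of Theorem \ref{th:main}. Theorems \ref{th:phase}, \ref{th:sojourn} and \ref{th:islands} are proved in \S\ref{sec:phase}, \S\ref{sec:sojourn} and \S\ref{sec:islands}.

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

We use the following standard facts; see Shiga \cite[\S2]{Shiga} and Mueller \cite{Mueller}. For every $f\in\Ct$ there is a unique continuous $\Ct$-valued solution of
\begin{equation}\label{mild}
u^f_t(x)=P_tf(x)+\int_{(0,t)\times\R}p_{t-s}(y-x)\sigma(u^f_s(y))\,W(\d s\,\d y).
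\end{equation}
It is a Markov process, and it solves \eqref{heat} in the weak sense as well. The \emph{comparison principle} states that the solution a.s.\ does not decrease if $f$ is increased, or if a nonnegative drift that is Lipschitz in $u$ is added. Define
\[
Z:=u^0,\qquad \mu(t):=\E[Z_t(0)^+],\qquad\bar\mu(t):=\max_{s\le t}\mu(s),\qquad\eta(t):=\frac{\bar\mu(t)}{t^\kappa}.
\]
The field $Z_t$ is stationary with mean zero, so $\E[Z_t(x)^\pm]=\mu(t)$ for all $x$.

The first lemma applies the observation of Crandall and Tartar \cite{CT} that a map which preserves order and mass is an $L^1$-contraction.

\begin{lemma}\label{lem:L1}
For all $f,g\in\Ct$,
\[
\E[(u^f_t(x)-u^g_t(x))^+]\le P_t(f-g)^+(x),\qquad \E[u^f_t(x)^\pm]\le P_tf^\pm(x)+\mu(t).
\]
Moreover $\mu(s+t)\le\mu(s)+\mu(t)$, and so $\bar\mu(t)\le Ct$ for $t\ge1$.
\end{lemma}

\begin{proof}
By comparison, $(u^f-u^g)^+\le u^{f\vee g}-u^g$. By \eqref{mild}, the right side has mean $P_t(f-g)^+$. Comparing $f$ with $0$ gives the second inequality. That inequality, with $f=Z_s$, and the Markov property give subadditivity.
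\end{proof}

The next lemma is known \cite{CKNP}; its second part is Newman's inequality \cite{Newman}.

\begin{lemma}\label{lem:FKG}
Any two nondecreasing square-integrable functionals of $u^f_t$ have nonnegative covariance. Consequently, if $\chi:\R\to[0,1]$ is nondecreasing with Lipschitz constant $L$, then
\[
\E\prod_{i=1}^n\chi(u^f_t(x_i))\le\prod_{i=1}^n\E\chi(u^f_t(x_i))+L^2\sum_{i<j}\Cov\big(u^f_t(x_i),u^f_t(x_j)\big).
\]
\end{lemma}

\begin{proof}
Adding a bounded, compactly supported function $h\ge0$ to the noise adds the drift $h\sigma(u)\ge0$. Hence the conditional expectation of a nondecreasing functional, given the $W$-measures of finitely many disjoint rectangles, is a nondecreasing function of these independent variables. Harris's inequality and martingale convergence prove the first claim.

Write $Y_i:=u^f_t(x_i)$. Both $L\sum_{i<n}Y_i-\prod_{i<n}\chi(Y_i)$ and $LY_n-\chi(Y_n)$ are nondecreasing. Therefore $\Cov(\prod_{i<n}\chi(Y_i),\chi(Y_n))\le L^2\sum_{i<n}\Cov(Y_i,Y_n)$. Now use induction on $n$.
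\end{proof}

For $r\ge1$, the rescaled field
\begin{equation}\label{scale}
v_s(y):=r^{-\kappa}u^f_{rs}(y\sqrt r)
\end{equation}
solves \eqref{heat} for another white noise, with coefficient $\tilde\sigma(z):=r^{1/4-\kappa}\sigma(r^\kappa z)$. Let $\beta_0:=1-1/(4\kappa)$, which equals $\beta$ unless $\beta=1$. Uniformly in $r$, we have $\tilde\sigma(z)\ge c|z|^{\beta_0}$. If $\beta<1$, then also $\tilde\sigma(z)\le C(r^{-\kappa}+|z|)^\beta$.

Let $[h]_r$ denote the $C^{1/8}[-1,1]$-norm of $y\mapsto h(y\sqrt r)$. The following bounds are standard; compare \cite{CD}.

\begin{lemma}\label{lem:mom}
Let $k\ge2$. Let $r\ge1$ if $\beta<1$, and $r=1$ if $\beta=1$. Then for $f\in\Ct$ and $s\le2r$,
\[
\|u^f_s(x)\|_k\le C_k\big(r^\kappa+P_s|f|(x)\big),\qquad\big\|[u^f_r]_r\big\|_k\le C_k\big(r^\kappa+P_{4r}|f|(0)\big).
\]
\end{lemma}

\begin{proof}
By scaling we may take $r=1$, provided that the constants depend on $\sigma$ only through its linear growth. Let $h:=1+|f|$. The function $y\mapsto p_{s-\tau}(x-y)P_\tau h(y)/P_sh(x)$ is a mixture of normal densities of variance $\tau(s-\tau)/s$. Thus
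\[
\int p_{s-\tau}(x-y)^2(P_\tau h(y))^2\,\d y\le(P_sh(x))^2\big(\tau^{-1/2}+(s-\tau)^{-1/2}\big).
\]
Burkholder's inequality and a Gronwall argument, applied to the Picard iterates, give the first bound. Next, $p_\tau\le\sqrt2\,p_{2\tau}$ and
\[
|p_\tau(x)-p_\tau(x')|\le C|x-x'|^{1/4}\tau^{-1/8}(p_{2\tau}(x)+p_{2\tau}(x')).
\]
The same computation therefore gives $\|u^f_1(x)-u^f_1(x')\|_k\le C_k|x-x'|^{1/4}P_4h(0)$ on $[-1,1]$. Apply Kolmogorov's continuity theorem.
\end{proof}

The next lemma is the central estimate. It says that the noise removes mass that is small on the scale $r^\kappa$, apart from the new mass that it creates. For a constant $A\ge1$, define
\[
F_r(f):=1\wedge\big(Ar^{-\kappa}P_{2r}f^+(0)\big).
\]

\begin{lemma}\label{lem:key}
There are $A,C<\infty$ such that for all $r\ge1$ and $f\in\Ct$,
\[
\E F_r(u^f_r)\le F_{2r}(f)+C\eta(r).
\]
\end{lemma}

\begin{proof}
By comparison we may assume $f\ge0$. Define $v$ by \eqref{scale} and write $\eta:=\eta(r)$. By Lemma \ref{lem:L1}, $\E[v_s(y)^-]\le\eta$ for $s\le1$. Put
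\[
\gamma:=1\vee(2\beta_0)\in[1,2),\qquad C_\gamma:=\frac{3-\gamma}{2-\gamma},
\]
and choose $\lambda$ so that $2C_\gamma2^{-\lambda}\le2^{-\kappa}$. In this proof $c$ and $C$ do not depend on $A$.

For $s\in[0,1]$ let $\varphi_s:=A(2-s)^{-\lambda}p_{2(2-s)}$. Then $\partial_s\varphi+\frac12\varphi''=-V\varphi$, where
\[
V_s(y):=\frac{y^2}{8(2-s)^2}-\frac{\lambda+1/4}{2-s}.
\]
We have $V\ge-\lambda'$ with $\lambda':=\lambda+1$. Fix $R_0$ so that $V\ge1$ off $B:=[-R_0,R_0]$. Define
\begin{gather*}
X_s:=\int\varphi_sv_s,\qquad I_s:=\int_B\varphi_sv_s^+,\qquad O_s:=\int_{B^c}\varphi_sv_s^+,\\
N_s:=\int(1+y^2)\varphi_sv_s^-\,\d y,\qquad Q_s:=\int\varphi_s^2\tilde\sigma(v_s)^2.
\end{gather*}
Then $\E N_s\le CA\eta$. The semimartingale $X$ has quadratic variation $Q_s\,\d s$, and its drift satisfies
\begin{equation}\label{drift}
-\int V\varphi v\le\min\{\lambda'I-O+N,\ \lambda'X+\lambda'N\}.
\end{equation}

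We may assume $X_0<1$, since otherwise $F_{2r}(f)=1$. Let $\zeta:=1\wedge\inf\{s:|X_s|=1\}$. By \eqref{drift}, $Y_s:=\e^{-\lambda's}X_s-\lambda'\int_0^sN$ is a supermartingale. Therefore
\begin{equation}\label{neg}
\E X_\zeta^-\le\e^{\lambda'}\E Y_\zeta^-\le\e^{\lambda'}\E Y_1^-\le CA\eta.
\end{equation}

On $[-1,1]$ let $g(x):=x-|x|^{3-\gamma}/(3-\gamma)$. Its derivative is absolutely continuous, with values in $[0,2]$, so It\^o's formula applies to $g(X)$. If $X\le0$, then $I\le N$. Hence, before time $\zeta$, the drift of $g(X)$ is at most
\begin{equation}\label{driftg}
CN+2\lambda'I\1_\Gamma-(1-\gamma/2)|X|^{1-\gamma}Q,\qquad\Gamma:=\{X>0,\ O<\lambda'I\}.
\end{equation}
We claim that for large $A$,
\begin{equation}\label{claim}
\E g(X_\zeta)\le2X_0+CA\eta.
\end{equation}

Suppose first that $\beta_0\ge1/2$. By Jensen's inequality, $Q\ge cA^2\int_B(v^+)^\gamma\ge cA^{2-\gamma}I^\gamma$. On $\Gamma$ we have $X\le(1+\lambda')I$, whence $|X|^{1-\gamma}Q\ge cA^{2-\gamma}I$. For large $A$, \eqref{driftg} is therefore at most $CN$, and \eqref{claim} follows.

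Suppose next that $\beta_0<1/2$, so that $\gamma=1$. Since $|v|\le|v|^{2\beta_0}+v^2$,
\[
I\le CA^{-1}Q+CA\int_Bv^2.
\]
For $s,\tau\in(0,1]$ and $z\in\R$, we have $\|p_\tau(\cdot-z)\|_{L^2(B)}\le C\tau^{-1/4}\e^{-z^2/4}\le C\tau^{-1/4}\varphi_s(z)/A$. Use this in \eqref{mild}, with the stochastic integral stopped at $\zeta$, to obtain
\[
\E\int_0^\zeta\!\!\int_Bv^2\le CA^{-2}\Big(X_0^2+\E\int_0^\zeta Q\Big).
\]
Thus $\E\int_0^\zeta I\le CA^{-1}(X_0+\E\int_0^\zeta Q)$. For large $A$, the last term of \eqref{driftg} absorbs the term involving $Q$. This proves \eqref{claim}.

Finally, $F_r(u^f_r)=1\wedge\int\varphi_1v_1^+\le|X_\zeta|+N_1$, and $|x|\le C_\gamma g(x)+Cx^-$ on $[-1,1]$. By \eqref{neg} and \eqref{claim},
\[
\E F_r(u^f_r)\le2C_\gamma X_0+CA\eta\le A(2r)^{-\kappa}P_{4r}f(0)+CA\eta.
\]
The left side is also at most $1$, and the lemma follows.
\end{proof}

From now on $A$ is fixed. If $t\ge r$, the lemma gives $\E F_r(Z_t)\le\E F_{2r}(Z_{t-r})+C\eta(r)$. If $t<r$, then $\E F_r(Z_t)\le A\eta(r)$. Iteration yields
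\begin{equation}\label{iterate}
\E F_r(\pm Z_t)\le C\sum_{j\ge0:\ 2^jr\le t+r}\eta(2^jr)\qquad(r\ge1,\ t\ge0).
\end{equation}

\begin{lemma}\label{lem:small}
Let $f$ be a stationary random function. If $1\le\rho\le s$, $L\ge1$ and $K>0$, then
\[
\E[K\wedge P_sf^+(0)]\le C\Big(\rho^\kappa+KL\sqrt{s/\rho}\Big)\E F_\rho(f)+\E\big[K\wedge2\e^{-L^2/4}P_{2s}f^+(0)\big].
\]
\end{lemma}

\begin{proof}
The last term bounds the contribution of $|y|>L\sqrt s$. Cover the remaining set by at most $CL\sqrt{s/\rho}$ adjacent intervals $B_i$ of length $\sqrt\rho$, with centers $x_i$. The weights $w_i:=\sqrt\rho\max_{B_i}p_s$ have a bounded sum, and $\int_{B_i}p_sf^+\le Cw_iP_{2\rho}f^+(x_i)$. The last quantity is at most $Cw_i\rho^\kappa F_\rho(f(x_i+\cdot))$, unless $F_\rho(f(x_i+\cdot))=1$. For each $i$, this exception has probability at most $\E F_\rho(f)$. If any exception occurs, use the bound $K$.
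\end{proof}

We can now show that $\mu$ is nearly additive on scales where $\eta$ is small. Write $\mu_k:=\bar\mu(2^k)$ and $\eta_k:=\eta(2^k)$.

\begin{lemma}\label{lem:add}
If $1\le n\le k$ and $\eta_k\le1$, then
\[
\mu_{k+1}\ge2\mu_k-C\sum_{j=0}^n2^{-\kappa j}\mu_{k-n+j}-C\big(2^{-n}+2^{(\kappa+2)n}\sqrt{\eta_k}\big)\mu_k.
\]
\end{lemma}

\begin{proof}
Choose $s\le2^k$ with $\mu(s)=\mu_k$, and let $\rho:=2^{k-n}$. If $s\le\rho$, then $\mu_{k-n}=\mu_k$ and there is nothing to prove. Otherwise, put
\[
Y_\pm:=P_sZ_s^\pm(0),\qquad S:=\E[Z_{2s}(0)^+\mid\F_s].
\]
Jensen's inequality gives $S\ge(Y_+-Y_-)^+$, and Lemma \ref{lem:L1} gives $S\ge\mu_k-Y_-$. Together,
\[
Y_++\mu_k-S\le(Y_+\wedge Y_-)+\mu_k\wedge(Y_+\vee Y_-).
\]
The variable $Y_+$ is nondecreasing in $Z_s$, the variable $Y_-$ is nonincreasing, and both have mean $\mu_k$. So $\P\{Y_+\wedge Y_->x\}\le(\mu_k/x)^2$ by Lemma \ref{lem:FKG}. With $K:=\mu_k/\sqrt{\eta_k}\ge\mu_k$, we find that
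\[
2\mu_k-\mu(2s)\le2\E(Y_+\wedge K)+\E(Y_-\wedge K)+\mu_k\sqrt{\eta_k}.
\]
Apply Lemma \ref{lem:small} with $L:=2^n$. By \eqref{iterate}, $\rho^\kappa\E F_\rho(\pm Z_s)\le C\sum_{j=0}^n2^{-\kappa j}\mu_{k-n+j}$. Also,
\[
KL\sqrt{s/\rho}\;\E F_\rho(\pm Z_s)\le K2^{3n/2}A\rho^{-\kappa}\mu_k\le A2^{(\kappa+2)n}\sqrt{\eta_k}\,\mu_k.
\]
The last term in Lemma \ref{lem:small} is at most $C2^{-n}\mu_k$.
\end{proof}

Every continuous martingale $X$ with $X_0=0$ satisfies
\begin{equation}\label{weak}
\lambda\,\P\{\langle X\rangle_T\ge\lambda^2\}\le2\E|X_T|\qquad(\lambda>0);
\end{equation}
to see this, stop $X$ when $|X|$ reaches $\lambda$. For $X_s:=P_{T-s}Z_s(0)$ we have $\langle X\rangle_T\ge c\sqrt T$. Hence
\begin{equation}\label{quarter}
\mu(T)\ge cT^{1/4}.
\end{equation}
The same idea shows that $\mu$ continues to grow after a scale where $\eta$ is not small.

\begin{lemma}\label{lem:dense}
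Let $\beta<1$ and $\eta_*>0$. There is $c>0$ with the following property. If $t\ge1$, $\mu(t)\ge\eta_*t^\kappa$, $T\ge4t$ and $H:=1+t^{-\kappa}\bar\mu(T)$, then
\[
\mu(T)\ge cH^{-3}t^\kappa(T/t)^{1/4},\qquad\text{and so}\qquad H\ge c(T/t)^{1/16}.
\]
\end{lemma}

\begin{proof}
Let $s\in[t,T-t]$, and write $\E'$ for expectation given $\F_{s-t}$. Lemma \ref{lem:L1}, applied at time $s$, shows that
\[
\E'|Z_{s+t}(0)|+\int p_t(y)\,\E'|Z_s(y)|\,\d y\ge2\mu(t).
\]
The event $\{P_{4t}|Z_{s-t}|(0)\le4Ht^\kappa\}$ has probability at least $1/2$. By Minkowski's inequality, $\int p_t(P_th)^2\le C(P_{4t}h(0))^2$ for $h\ge0$. So on that event, Lemma \ref{lem:mom} gives
\[
\E'[Z_{s+t}(0)^2]+\int p_t(y)\,\E'[Z_s(y)^2]\,\d y\le CH^2t^{2\kappa}.
\]
Let $\omega(s):=\P\{|Z_s(0)|>\mu(t)/2\}$. The Cauchy--Schwarz inequality and stationarity imply $\omega(s)+\omega(s+t)\ge cH^{-2}$. Now consider
\[
\Xi:=\int_0^T\!\!\int p_{T-s}(y)^2\1_{\{|Z_s(y)|>\mu(t)/2\}}\,\d y\,\d s.
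\]
We have $\Xi\le\sqrt T$ and $\E\Xi\ge cH^{-2}\sqrt T$. Thus $\Xi\ge cH^{-2}\sqrt T$ with probability at least $cH^{-2}$. By \eqref{growth}, the martingale used for \eqref{quarter} has $\langle X\rangle_T\ge ct^{2\kappa-1/2}\Xi$. Apply \eqref{weak}. The bound on $H$ follows because $\mu(T)\le Ht^\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemma \ref{lem:L1}, $\E|u_t(x)|$ differs from $2\mu(t)$ by at most $\sup|u_0|$. The upper bounds follow from Lemmas \ref{lem:L1} and \ref{lem:mom}.

Call $k$ a \emph{record} if $2^{-k/32}\mu_k\ge2^{-j/32}\mu_j$ for all $0\le j\le k$. By \eqref{quarter} there are infinitely many records. At a record, Lemma \ref{lem:add} gives
\[
\mu_{k+1}/\mu_k\ge2-C2^{-n/32}-C2^{(\kappa+2)n}\sqrt{\eta_k}.
\]
Take $n:=\lfloor\log_2(1/\eta_k)/(4\kappa+8)\rfloor$. Since $\eta_k\ge\mu_02^{-\kappa k}$, we have $1\le n\le k$ when $k$ is large and $\eta_k$ is small. Hence there are $\theta,\eta_*>0$ such that
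\begin{equation}\label{ratio}
\mu_{k+1}/\mu_k\ge2-C\eta_k^\theta\ge2^{1/32}
\end{equation}
at every large record $k$ with $\eta_k\le\eta_*$. In this situation $k+1$ is also a record.

In Case 1, $\eta_k\le C2^{-(\kappa-1)k}$ by Lemma \ref{lem:L1}. So every large $k$ is a record, and $\sum_k\eta_k^\theta<\infty$. By \eqref{ratio}, $\mu_k\ge c2^k$. Subadditivity implies that $\mu(t)/t$ has a limit, and this limit must be positive.

In Case 2, decrease $\eta_*$ so that $2-C\eta_*^\theta\ge2^\kappa$. Let $k$ be a large record. If $\eta_k\le\eta_*$, then $k+1$ is a record and $\eta_{k+1}\ge\eta_k$. If $\eta_k>\eta_*$, choose $t\in[1,2^k]$ with $\mu(t)=\mu_k$. Then $\eta_*t^\kappa\le\mu_k\le Ct^\kappa$, and Lemma \ref{lem:dense} gives
\[
\mu_{k+n}\ge(c2^{n/16}-C)\mu_k\qquad(n\ge2).
\]
So another record occurs within a bounded number $n_0$ of steps, and $\eta_j\ge2^{-\kappa n_0}\eta_*$ up to and including that record. By induction, $\inf_k\eta_k>0$.

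Finally, for large $T$ choose $t\le T/4$ with $\mu(t)=\bar\mu(T/4)\ge cT^\kappa$. Then $t\asymp T$, so $H$ is bounded in Lemma \ref{lem:dense}. That lemma gives $\mu(T)\ge cT^\kappa$.
\end{proof}

\section{Proof of Theorem \ref{th:phase}}\label{sec:phase}

Case 2 is now immediate. The moment bounds are in Lemma \ref{lem:mom}, and $\E[u_t(x)^\pm]\ge\mu(t)-\sup|u_0|\ge ct^\kappa$ for large $t$. The Paley--Zygmund inequality gives the stated probabilities. If $U$ were a steady state, then Lemma \ref{lem:L1} and \eqref{moderate} would give $t^{-\kappa}|U_t(0)-Z_t(0)|\to0$ in probability. This is impossible, because the law of $U_t(0)$ does not depend on $t$.

For the rest of the paper we assume Case 1, so that $\eta(r)\le Cr^{1-\kappa}$ with $\kappa>1$. Write $\Phi_{s,t}f$ for the solution at time $t$ that starts from $f$ at time $s$.

A \emph{periodic state} is defined like a steady state, except that only integer shifts of time are required to preserve the law. By Lemma \ref{lem:L1}, a periodic state is moderate at every time. Iterating Lemma \ref{lem:key} shows that
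\begin{equation}\label{apriori}
\E F_r(\pm U_t)\le Cr^{1-\kappa}\qquad(r\ge1,\ t\in\R).
\end{equation}
[Take $r$ to be a power of $2$ first, and note that $F_r\le CF_{r'}$ for $r\le r'\le2r$.] By the Borel--Cantelli lemma, any random function $f$ that obeys such a bound satisfies
\begin{equation}\label{poly}
\int_{-\ell}^\ell|f|=O(\ell^{1+2\kappa})\qquad\text{a.s.\ as }\ell\to\infty.
\end{equation}

The following Liouville property is the source of uniqueness. Its first step, It\^o's formula for the logarithm of a mass, is familiar from the study of directed polymers \cite{CH,CSY}.

\begin{lemma}\label{lem:Liouville}
Let $U'\ge U$ be periodic states such that $(U',U,\dot W)$ is jointly stationary under shifts of space and integer shifts of time. Then $U'=U$.
\end{lemma}

\begin{proof}
After shifting time by an independent uniform variable on $[0,1]$, we may assume stationarity under all time shifts. Let $D:=1+U'-U\ge1$ and $H:=\sigma(U')-\sigma(U)$, so that $\partial_tD=\frac12D''+H\dot W$. For $\ell\ge1$ put
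\[
\varphi(y):=\frac1{\cosh(y/\ell)},\qquad X_s=X_s(\ell):=\int\varphi D_s,\qquad q_s:=X_s^{-2}\int\varphi^2H_s^2.
\]
Because $\varphi''\le\varphi/\ell^2$, there is a continuous local martingale $M$ with $\d\langle M\rangle_s=q_s\,\d s$ and
\begin{equation}\label{log}
\log X_t\le\log X_0+\frac t{2\ell^2}+M_t-\frac12\langle M\rangle_t.
\end{equation}
The variables $\log X_t$ have a common law, and $M_t=o(t+\langle M\rangle_t)$ a.s. Divide by $t$ and use the ergodic theorem to find that
\begin{equation}\label{q}
\E q_0\le\ell^{-2}.
\end{equation}

Our main task is to show that $X_0(\ell)$ is of order $\ell$ along a sequence of scales. Fix $\delta>0$. For $K\ge1$ let $B:=[-K\ell,K\ell]$, and call $\ell$ \emph{good} if $\int_B\varphi D_0\ge X_0/2$. If $\ell$ is not good, then $X_0(2\ell)\ge\frac14\e^{K/2}X_0(\ell)$. The function $X_0(\cdot)$ is increasing, and is $O(\ell^{1+2\kappa})$ by \eqref{poly}. So for a large nonrandom $K$, the set of $n$ for which $2^n$ is not good a.s.\ has upper density at most $\delta/2$. By Fatou's lemma, there are arbitrarily large nonrandom $\ell$ that are good with probability at least $1-\delta$. We consider only such $\ell$.

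Let $t:=\epsilon\ell^2$ with $\epsilon\le1$. Since $\varphi(x)\le\e^{|x-y|/\ell}\varphi(y)$, there are absolute constants $C$ and $c_0$ such that
\begin{equation}\label{spread}
\varphi P_tD_0\le\frac{CX_0}{\ell\sqrt\epsilon},\qquad\text{and}\qquad\int_B\varphi P_tD_0\ge c_0X_0\ \text{ if $\ell$ is good}.
\end{equation}
Let $\zeta:=\inf\{s\ge0:X_s\ge2X_0\}$. By \eqref{log}, \eqref{q} and Doob's inequality, $\P\{\zeta\le t\}\le C\epsilon$. On $\{\zeta>t\}$ we have $D_t=P_tD_0+N$, where
\[
N(x):=\int_{(0,t\wedge\zeta)\times\R}p_{t-s}(y-x)H_s(y)\,W(\d s\,\d y).
\]
By the It\^o isometry and \eqref{q},
\[
\E\Big[X_0^{-2}\int\varphi^2N^2\Big]\le C\int_0^t\frac{\E q_s}{\sqrt{t-s}}\,\d s\le\frac{C\sqrt\epsilon}\ell.
\]
Hence $\E[X_0^{-1}\int_B\varphi|N|]\le CK^{1/2}\epsilon^{1/4}$. Choose $\epsilon$ small, independently of $\ell$. By \eqref{spread}, with probability at least $1-3\delta$ we then have, for every $\lambda>0$,
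\[
\frac{c_0X_0}2\le\int_B\varphi\,(D_t\wedge P_tD_0)\le2K\ell\lambda+\frac{CX_0}{\ell\sqrt\epsilon}\,|\{x\in B:D_t(x)>\lambda\}|.
\]
The last set has mean measure $2K\ell\,\P\{D_0(0)>\lambda\}$. For large $\lambda$, independent of $\ell$, the last term is therefore at most $c_0X_0/4$ with probability at least $1-\delta$. Thus $\P\{X_0\le C_\delta\ell\}\ge1-4\delta$.

Combined with \eqref{q}, this gives $\P\{\int\varphi^2H_0^2\le C_\delta'\}\ge1-5\delta$. Let $\ell\to\infty$ and then $\delta\to0$. We find that $\int H_0^2<\infty$ a.s. By stationarity and continuity, $H\equiv0$.

Now $D_t=P_tD_0$. Because $D_0\ge1$ satisfies \eqref{poly}, we have $D_t(x)/D_t(0)\to1$ as $t\to\infty$, for every $x$. By stationarity, $D$ is constant in space, and hence in time. So $U'=U+d$ for a random constant $d\ge0$, and $\sigma(z+d)=\sigma(z)$ for all $z$ in the range of $U$.

That range is a.s.\ an unbounded interval. Indeed, fix a nonzero $\psi\in C_c^\infty(\R)$. The local martingale $\int\psi(U_t-U_0)-\frac12\int_0^t\!\int\psi''U_s$ has quadratic variation that grows at a rate bounded below. It is a time-changed Brownian motion, so its oscillations over unit time intervals are a.s.\ unbounded. This excludes a bounded $U$.

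If $d>0$, then $\sigma$ is periodic on a half-line, which contradicts \eqref{growth}. Hence $d=0$.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $\{V_n\}_{n\in\Z}$ be adapted, moderate, $\Ct$-valued, and jointly stationary with the noise. Suppose that $V_{n+1}\ge\Phi_{n,n+1}V_n$ for all $n$, or that the reverse inequality holds for all $n$. Then there is a periodic state $U$ such that, for every integer $t$, $\Phi_{-n,t}V_{-n}\to U_t$ monotonically, and in probability in $\Ct$.
\end{lemma}

\begin{proof}
By comparison, $V^n_t:=\Phi_{-n,t}V_{-n}$ is monotone in $n$. Let $U_t$ be its pointwise limit. If $r$ is a power of $2$ and $n+t=2^j-r$, then Lemma \ref{lem:key} gives
\[
\E F_r(\pm V^n_t)\le\E F_{2^j}(\pm V_0)+Cr^{1-\kappa}.
\]
By Fatou's lemma, $U_t$ satisfies \eqref{apriori}, and hence \eqref{poly}.

By monotonicity, $|V^n_{t-1}|\le|V_{t-1}|+|U_{t-1}|$. Thus $\sup_nP_4|V^n_{t-1}|(x)$ grows subexponentially in $x$. Lemma \ref{lem:mom}, applied conditionally with $r=1$, shows that $\{V^n_t\}_n$ is tight in $\Ct$. So the convergence holds in probability in $\Ct$. Lemma \ref{lem:L1} now gives $U_{t+1}=\Phi_{t,t+1}U_t$. Define $U$ at the remaining times by means of $\Phi$.
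\end{proof}

\begin{proof}[Proof of Theorem \ref{th:phase} in Case 1]
First, any two jointly stationary periodic states $U$ and $U'$ are equal. Indeed, $V_n:=U_n\vee U'_n$ satisfies $V_{n+1}\le\Phi_{n,n+1}V_n$. Lemma \ref{lem:limit} produces a periodic state above both $U$ and $U'$, and by Lemma \ref{lem:Liouville} it equals both.

For existence, fix $K\ge\sup|u_0|$. Set $V^{(N)}_{-N}:=K$ and
\begin{equation}\label{clip}
V^{(N)}_{n+1}:=K\vee\Phi_{n,n+1}V^{(N)}_n\qquad(n\ge-N).
\end{equation}
By comparison, each step adds mass of mean at most $c_K:=\E[(K-u^K_1(0))^+]$ at each point. The flow preserves the mean. So for integers $r\ge1$, the function $V^{(N)}_{n+r}-\Phi_{n,n+r}V^{(N)}_n$ is nonnegative with mean at most $c_Kr$. Lemma \ref{lem:key} gives
\[
\E F_r(V^{(N)}_{n+r})\le\E F_{2r}(V^{(N)}_n)+C_Kr^{1-\kappa}.
\]
Also, $\E F_r(V^{(N)}_n)\le Ar^{-\kappa}(K+c_Kr)$ when $n+N<r$. By iteration, $\E F_r(V^{(N)}_n)\le C_Kr^{1-\kappa}$ for all $n$ and $N$.

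The functions $V^{(N)}_n$ increase with $N$. As in the proof of Lemma \ref{lem:limit}, they converge in $\Ct$ to a moderate stationary sequence $V_n$ that satisfies the recursion \eqref{clip}. In particular, $V_n\ge K$ and $V_{n+1}\ge\Phi_{n,n+1}V_n$. Lemma \ref{lem:limit} now produces a periodic state $U$, which is a function of the noise. The same construction on the time grid $s+\Z$ yields the same state, by the first paragraph. Hence $U$ is a steady state. Any steady state is jointly stationary with $U$, and so is equal to $U$.

The symmetric construction gives a sequence $V'_n\le-K$, which leads to the same $U$. Since $V'_{-n}\le u_0\le V_{-n}$, comparison shows that $\Phi_{-n,-1}u_0\to U_{-1}$ in probability in $\Ct$. By Lemmas \ref{lem:L1} and \ref{lem:mom}, $\Phi_{-n,s}u_0-U_s$ tends to zero on compact sets in probability, uniformly in $s\in[0,1]$. This difference has the same law as $u_{n+s}-U_{n+s}$.
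\end{proof}

\section{Proof of Theorem \ref{th:sojourn}}\label{sec:sojourn}

Let $Y$ be either $U$ or $Z$. By \eqref{iterate} and \eqref{apriori}, $\E F_r(\pm Y_t)\le Cr^{1-\kappa}$. For $M\ge1$ and $r:=M^{1/\kappa}$, Lemma \ref{lem:L1} gives
\begin{equation}\label{trunc}
\E[M\wedge Y_t(0)^\pm]\le\mu(r)+\E[M\wedge P_rY_{t-r}^\pm(0)]\le CM^{1/\kappa}.
\end{equation}
[If $Y=Z$ and $t<r$, use $\mu(t)\le Cr$ instead.] When $\beta<1$ we have $1-1/\kappa=4\beta-3$, and \eqref{trunc} proves the upper bound in \eqref{tail}.

When $\beta=1$, the number $\kappa$ is arbitrary, so \eqref{trunc} shows that all moments of order less than one are finite. Apply \eqref{weak} to $P_{T-s}U_s(0)-P_TU_0(0)$ to see that $\E|U_0(0)|\ge cT^{1/4}$ for every $T$. This proves the theorem for $\beta=1$. From now on, $3/4<\beta<1$.

\begin{lemma}\label{lem:Z}
There are $B\ge1$ and $\epsilon>0$ such that, for all large $M$ and $r:=(BM)^{1/\kappa}$,
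\begin{gather}
\P\{Z_r(0)>3M\}\ge cr^{1-\kappa},\label{Z1}\\
\int\Cov(Z_r(0),Z_r(x))\,\d x\le Cr^{\kappa+3/2},\label{Z2}\\
\P\{P_r|U_0|(0)>r^{1-\epsilon}\}\le Cr^{-\epsilon}.\label{Z3}
\end{gather}
\end{lemma}

\begin{proof}
Rescale $Z$ by \eqref{scale}. Since $1\le2\beta\le2$, we have $\tilde\sigma(z)^2\le C(r^{-\kappa}+|z|+z^2)$. Also $\E|v_s(0)|\le Cr^{1-\kappa}$ for $s\le1$. The It\^o isometry and Gronwall's lemma show that $\E[v_s(0)^2]$ and $\E[\tilde\sigma(v_s(0))^2]$ are at most $Cr^{1-\kappa}$. In the original variables,
\[
\E[Z_r(0)^2]\le Cr^{\kappa+1},\qquad\E[\sigma(Z_s(0))^2]\le Cr^{\kappa+1/2}\quad(s\le r).
\]
The integral in \eqref{Z2} equals $\int_0^r\E[\sigma(Z_s(0))^2]\,\d s$, so \eqref{Z2} holds.

By Theorem \ref{th:main} and \eqref{trunc}, $\E[(Z_r(0)-3M)^+]\ge(c-CB^{-1/\kappa})r$. Choose $B$ large and use the Cauchy--Schwarz inequality to obtain \eqref{Z1}.

Finally, apply Lemma \ref{lem:small} with $s=K=r$, $\rho=r^{1-2\epsilon}$ and $L=r^\epsilon$. Together with \eqref{apriori}, it gives
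\[
\E[r\wedge P_r|U_0|(0)]\le C\big(r^{1-2\epsilon}+r^{1+2\epsilon-(1-2\epsilon)(\kappa-1)}+r^{2-\kappa}\big).
\]
For small $\epsilon$ this is at most $Cr^{1-2\epsilon}$, and \eqref{Z3} follows.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{th:sojourn}]
Let $M$ and $r$ be as in Lemma \ref{lem:Z}, and define
\[
G:=\{x:\ P_r|U_0|(x)\le r^{1-\epsilon}\}.
\]
This set is $\F_0$-measurable, and therefore independent of $Z_r$. By Lemma \ref{lem:L1},
\begin{equation}\label{close}
\P\big(|U_r(x)-Z_r(x)|>M\mid\F_0\big)\le Cr^{1-\kappa-\epsilon}\qquad(x\in G).
\end{equation}
With \eqref{Z1} and \eqref{Z3}, this gives $\P\{U_r(0)>M\}\ge cr^{1-\kappa}$. So \eqref{tail} holds, and with it the assertion about moments.

By \eqref{tail}, the set $\{x\in[0,2R]:U_0(x)\ge R^\alpha\}$ has mean measure at most $CR^{1-(4\beta-3)\alpha}$. The upper bound on $|E_\alpha(R)|$ follows from Markov's inequality, the Borel--Cantelli lemma along $R=2^n$, and monotonicity.

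For the lower bound, let $\alpha<1/(2\beta-1)$, $M:=(2R)^\alpha$ and $G':=G\cap[R/3,2R/3]$. By \eqref{Z3}, $|G'|\ge R/6$ outside an event of probability at most $Cr^{-\epsilon}$. Define
\[
\chi(z):=1\wedge(z/M-2)^+,\qquad S:=\int_{G'}\chi(Z_r(x))\,\d x.
\]
When $|G'|\ge R/6$, the conditional mean of $S$ given $\F_0$ is at least $cRr^{1-\kappa}$. By Lemma \ref{lem:FKG} and \eqref{Z2}, its conditional variance is at most $CRr^{3/2-\kappa}$. So $S$ is less than half of its conditional mean with probability at most
\[
Cr^{\kappa-1/2}/R\le CR^{\alpha(2\beta-1)-1}.
\]
By \eqref{close}, the subset of $G'$ on which $|U_r-Z_r|>M$ has mean measure at most $CRr^{1-\kappa-\epsilon}$. Since $U_r$ and $U_0$ have the same law, we conclude that
\begin{equation}\label{middle}
|\{x\in[R/3,2R/3]:\ U_0(x)>(2R)^\alpha\}|\ge cR^{1-(4\beta-3)\alpha}
\end{equation}
with probability at least $1-CR^{-c}$. The Borel--Cantelli lemma along $R=2^n$ and monotonicity give the lower bound.

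It remains to treat large $\alpha$. Let $\alpha'>1/(2\beta-1)$ and $\delta>0$, and now define $r$ by $r^\kappa=R^{\alpha'}$. Condition on $\F_{-r}$ and use \eqref{apriori} and Lemma \ref{lem:mom}. For every $k\ge2$,
\[
\P\{[U_0]_r>R^{\alpha'+\delta}\}\le Cr^{1-\kappa}+C_kR^{-k\delta}.
\]
The quantity $(1+R/\sqrt r)r^{1-\kappa}$ is bounded by a negative power of $R$. Hence a.s., for all large $R=2^n$,
\begin{equation}\label{holder}
[U_0(j\sqrt r+\cdot)]_r\le R^{\alpha'+\delta}\qquad\text{for all integers }0\le j\le1+2R/\sqrt r.
\end{equation}
In particular, $E_\alpha(R)$ is eventually empty whenever $\alpha>\alpha'+\delta$.
\end{proof}

\section{Proof of Theorem \ref{th:islands}}\label{sec:islands}

The upper bound rests on a persistence estimate.

\begin{lemma}\label{lem:persist}
For every $a\in\R$, we have $\P\{U_0>a\text{ on }[0,\ell]\}\le\ell^{2-2\kappa+o(1)}$ as $\ell\to\infty$.
\end{lemma}

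\begin{proof}
We first show that for each fixed $\rho\ge1$ there is $c_1>0$ such that
\begin{equation}\label{dip}
\P\{u^f_\rho(0)<a-1\}\ge c_1\qquad\text{whenever }F_\rho(f)<1.
\end{equation}
By comparison we may take $f\ge0$. Then $P_\rho f(0)$ and $\|u^f_\rho(0)\|_3$ are bounded uniformly in $f$. Let $\Lambda$ be the Girsanov density that adds the drift $-K$ on $[0,\rho]\times[-1,1]$. Since $\inf\sigma>0$, the norm $\|\Lambda\|_3$ is also bounded uniformly in $f$. For a large fixed $K$, \eqref{mild} gives $\E[\Lambda(a-1-u^f_\rho(0))]\ge1$. H\"older's inequality proves \eqref{dip}.

Fix a small $\epsilon>0$. Let $r$ be the largest power of $2$ with $r^{1/2+2\epsilon}\le\ell$. Put $N:=\lfloor r^\epsilon\rfloor$ and $x_i:=ir^{1/2+\epsilon}$ for $1\le i\le N$, and let $x_{ij}:=(x_i+x_j)/2$. Define
\[
\Omega_0:=\{F_r(\pm U_0(x_{ij}+\cdot))\le1/4\text{ for all }i,j\le N\}.
\]
There are at most $2N$ distinct points $x_{ij}$, so $\P(\Omega_0^c)\le Cr^{1-\kappa+\epsilon}$ by \eqref{apriori}. We now condition on $\F_0$ and work on $\Omega_0$.

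Let $\rho$ be a large fixed power of $2$. Iterating Lemma \ref{lem:key} shows that $F_\rho(U_{r-\rho}(x_i+\cdot))$ has conditional mean at most $\frac14+C\rho^{1-\kappa}\le\frac12$. By \eqref{dip}, $U_r(x_i)<a-1$ with conditional probability at least $c_1/2$.

For $i\ne j$, the conditional covariance of $U_r(x_i)$ and $U_r(x_j)$ is
\[
\int_0^rp_{2(r-s)}(x_i-x_j)\int p_{(r-s)/2}(y-x_{ij})\,\E[\sigma(U_s(y))^2\mid\F_0]\,\d y\,\d s.
\]
By Lemma \ref{lem:mom} and Minkowski's inequality, the inner integral is at most
\[
C\sqrt{r/s}\,\big(r^\kappa+P_r|U_0|(x_{ij})\big)^2\le Cr^{2\kappa}\sqrt{r/s}.
\]
So the covariance is at most $Cr^{1+2\kappa}\exp(-r^{2\epsilon}/8)$. Lemma \ref{lem:FKG}, with $\chi(z):=1\wedge(z-a+1)^+$, now gives
\[
\P\{U_r>a\text{ on }[0,\ell]\}\le Cr^{1-\kappa+\epsilon}+(1-c_1/2)^N+CN^2r^{1+2\kappa}\e^{-r^{2\epsilon}/8}.
\]
The last two terms decay faster than any power of $\ell$, and $\epsilon$ is arbitrary.
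\end{proof}

\begin{proof}[Proof of Theorem \ref{th:islands}]
Let
\[
\nu:=\frac1{2\kappa-1}=\frac{2-2\beta}{2\beta-1}<1,
\]
and take $\ell:=R^{\nu'}$ with $\nu<\nu'<1$. By Lemma \ref{lem:persist}, the probability that $U_0>a$ on some subinterval of $[0,2R]$ of length $3\ell$ is at most $R\ell^{1-2\kappa+o(1)}$. This is bounded by a negative power of $R$. By the Borel--Cantelli lemma, a.s.\ there is no such interval for all large $R=2^n$. The upper bound follows by monotonicity.

For the lower bound, choose $0<\alpha<1/(2\beta-1)<\alpha'$ and $\delta>0$, and let $r^\kappa=R^{\alpha'}$. A.s., for all large $R=2^n$, \eqref{middle} provides a point $x_0\in[R/3,2R/3]$ with $U_0(x_0)>R^\alpha$. By \eqref{holder}, $U_0(x)>R^\alpha/2>b$ whenever
\[
|x-x_0|\le2^{-8}R^{\alpha'/(2\kappa)-8(\alpha'+\delta-\alpha)}.
\]
By the first paragraph, the component of $\{U_0>a\}$ that contains $x_0$ reaches neither $0$ nor $R$. Its closure is therefore an $(a,b)$-island in $[0,R]$. Let $\alpha$ and $\alpha'$ tend to $1/(2\beta-1)$, and let $\delta\to0$. The exponent in the last display tends to $\nu$. Since $J(a,b;R)$ is nondecreasing in $R$, the proof is complete.
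\end{proof}

\end{document}
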